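\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[ruled,vlined,linesnumbered]{algorithm2e}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{observation}[theorem]{Observation}

\newcommand{\setZ}{\mathbb Z}
\newcommand{\FFF}{\mathcal F}
\newcommand{\Exp}{\mathbb E}
\newcommand{\TRUE}{\mathtt{true}}
\newcommand{\FALSE}{\mathtt{false}}
\newcommand{\Advance}{\textup{\textsc{Advance}}}
\newcommand{\Leader}{\textup{\textsc{Leader}}}
\DontPrintSemicolon
\SetArgSty{textup}

\title{Cycle Leaders of a Permutation\\ in Optimal Time and Constant Workspace}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We give a short deterministic algorithm that lists one element from every cycle of a read-only permutation of $n$ elements, and thereby permutes an array in place.
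It runs in $O(n\log n)$ time and uses $O(\log n)$ bits of workspace, whereas the best earlier deterministic bounds were $O(n\log n)$ time with $O(\log^2n)$ bits and $O(n^{1+\varepsilon})$ time with $O(\log n)$ bits.
We also prove that its running time is optimal.
More generally, for $\log n\leq S\leq n/2$, listing the cycle leaders with $O(S)$ bits takes $\Theta(n\log(n/S))$ time.
The lower bound holds even for randomized algorithms that can also evaluate the inverse permutation.
\end{abstract}

\section{Introduction}

A set of cycle leaders of a permutation $\pi$ of $\{1,\ldots,n\}$ is a set with exactly one element on each cycle of $\pi$.
We consider the problem of listing such a set when the only access to $\pi$ is to evaluate $\pi(x)$ for a given $x$.
The leaders give the number of cycles, their lengths, and the sign of $\pi$.
Their main use is to rearrange an array according to $\pi$ without a second array: it suffices to rotate the items along each cycle once, starting from its leader.
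Transposing a rectangular matrix in place is a standard example, and one in which $\pi$ is computed rather than stored, so that its cycles cannot be marked.

We give a deterministic algorithm that lists cycle leaders in $O(n\log n)$ time using a constant number of variables, each holding an element or a counter.
With $O(S)$ bits of memory, where $\log n\leq S\leq n/2$, a variant of it runs in $O(n\log(n/S))$ time.
We prove a matching lower bound for every such $S$.
This determines the time--space trade-off of the problem up to constant factors.

We work in the \emph{limited workspace model}, a RAM with words of $\Theta(\log n)$ bits in which the input cannot be modified and the output is written to a stream that cannot be read.
All other memory is called \emph{workspace}, and \emph{constant workspace} means $O(1)$ words, that is, $O(\log n)$ bits.
An evaluation of $\pi$ is called a \emph{query} and takes constant time.
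Our lower bound counts only queries and puts no restriction on the computation between them.

The problem is easy to solve in linear time with $n$ bits that mark the visited elements.
In constant workspace, one can walk from each element $x$ until a smaller element appears or the walk returns to $x$.
This takes quadratic time in the worst case, and Knuth~\cite{Knu71} showed that it takes $O(n\log n)$ time on average.
Fich, Munro, and Poblete~\cite{FMP95} obtained $O(n\log n)$ time in the worst case with $O(\log^2n)$ bits, and $O(n^2/S)$ time with $S+O(\log n)$ bits.
They also reached $O(n\log n)$ time in constant workspace under either of two additional assumptions: that $\pi^{-1}$ can be evaluated as well, or, following a suggestion of Impagliazzo, that the algorithm may use a random hash function.
Whether both assumptions can be dropped has remained open since their work, which first appeared in 1990.
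The closest result is due to Dudek, Gawrychowski, and Pokorski~\cite{DGP21}, who gave the first subquadratic deterministic algorithm in constant workspace.
It takes $O(n^{1+\varepsilon})$ time for any fixed $\varepsilon>0$, with a number of variables that grows as $\varepsilon$ decreases.
Algorithms that overwrite a stored permutation, such as those for inverting it~\cite{EMR16,Gus19}, do not apply to a read-only input.
We know of no earlier superlinear lower bound for the problem.
The $\Omega(n\log n)$ bounds on the number of messages needed to elect a leader in a ring of processors~\cite{PKR84} do not carry over, because a sequential algorithm can query anywhere and can take information from one cycle to another.

We now outline the algorithm, which is given in full as Algorithms~\ref{alg:advance} and~\ref{alg:leader}.
Every element $x$ is tested separately.
The test starts with two pointers, at $x$ and at $\pi(x)$, and proceeds in rounds with radii $r=1,2,4,\ldots$.
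In a round, each pointer moves $r$ steps forward and then continues to the first element that is smallest within distance $r$ on both sides.
The test fails if the rear pointer catches up with the front one, and it succeeds if the front pointer gets exactly one lap ahead.
The front pointer of $x$ follows the same route as the rear pointer of $\pi(x)$, and no pointer overtakes another.
Therefore, after each round, the gaps between the two pointers add up, over all elements of a cycle, to the length of that cycle.
The cost of a round is proportional to these gaps, so it is linear in total.
After logarithmically many rounds, only one gap is left.

The pointers are moved by a \emph{tandem walk}, which we take from the common tangent algorithm of Abrahamsen and Walczak~\cite{AW18}, who trace it to Even and Shiloach~\cite{ES81}.
In that algorithm, a candidate tangent is checked by two scans that advance alternately.
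The first violation found by either scan moves the candidate forward, and this progress pays for the discarded work of the other scan.
Correctness follows from an invariant saying that the candidate never passes a certain target.
We use the same scheme to check a candidate minimum, with one scan for the $r$ elements before it and one for the $r$ elements after it.
Both scans run \emph{forward}, so $\pi^{-1}$ is not needed.
A violation in either half then rules out all the positions that the second scan has passed.

Local minima at doubling radii go back to the ring election algorithm of Hirschberg and Sinclair~\cite{HS80}.
Shifting the candidates forward to make up for one-way access is the idea of Peterson~\cite{Pet82} and of Dolev, Klawe, and Rodeh~\cite{DKR82}.
The algorithms in~\cite{FMP95,DGP21} adapt it by defining the minima of each level among those of the previous level, and they keep pointers for all levels at once.
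Our minima are defined directly on the cycle, so a round needs nothing from the earlier rounds except two pointers and their distance.

The lower bound follows the method of Borodin and Cook~\cite{BC82}, which cuts a computation into blocks and limits the progress of each block.
We use random permutations in which about half of the elements form one long cycle and the others are spread evenly over $k=\Theta(\log(n/S))$ cycle lengths.
Progress is measured by the total length of the short cycles whose leaders are reported.
A walk of $\ell$ steps yields only $O(\ell/k)$ progress in expectation.
Reporting elements without walking around their cycles does not help, as two of them would soon lie on the long cycle.

Section~\ref{sec:terminology} fixes the notation.
Section~\ref{sec:algorithms} presents the algorithms and states the results.
These are proved in Section~\ref{sec:correctness}, except for the main lemma behind the lower bound, to which Section~\ref{sec:main-lemma} is devoted.
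Section~\ref{sec:conclusion} lists some consequences and open questions.

\section{Basic terminology and notation}
\label{sec:terminology}

We write $[n]=\{1,\ldots,n\}$, and logarithms are to base $2$.
Throughout, $\pi$ is a permutation of $[n]$, viewed as a directed graph with \emph{arcs} $(x,\pi(x))$.
An algorithm solves the \emph{cycle leader problem} if it reports exactly one element of each cycle of $\pi$, in any order.

To analyze a single cycle, of length $N$, we unroll it.
We choose one of its elements $c[0]$ and let $c[i]=\pi^i(c[0])$ for all $i\in\setZ$.
The integers $i$ are called \emph{positions}.
They are not reduced modulo $N$, and $c[i]=c[j]$ holds if and only if $i\equiv j\pmod N$.
Positions appear only in the analysis, while the algorithms store elements.

For an integer $r\geq 1$, a position $m$ is an \emph{$r$-minimum} if $c[m]\leq c[j]$ for all $j$ with $|j-m|\leq r$.
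Every position of the smallest element of the cycle is an $r$-minimum, so we can define
\[
f_r(i)=\min\{m\colon m\geq i+r\text{ and $m$ is an $r$-minimum}\}.
\]

\begin{lemma}
\label{lem:basic}
Any two distinct $r$-minima differ by at least $\min(r+1,N)$.
The function $f_r$ is non-decreasing and satisfies $f_r(i+N)=f_r(i)+N$ and $i+r\leq f_r(i)<i+r+N$ for all $i$.
\end{lemma}

\begin{proof}
Two $r$-minima at distance at most $r$ hold the same element, so they are congruent modulo $N$.
The other claims hold because the set of $r$-minima is non-empty and invariant under a shift by $N$.
\end{proof}

\section{Algorithms}
\label{sec:algorithms}

Algorithm~\ref{alg:advance} is the tandem walk.
Given an element $a=c[i]$ and a radius $r$, it looks for the position $f_r(i)$.
The current candidate is the position $m=i+r+\delta$, and $s$ is the element there.
The variable $v_0$ scans the positions $m-r,\ldots,m-1$, the variable $v_1$ scans the positions $m+1,\ldots,m+r$, and $t$ counts the steps made by each scan.
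When either of them meets an element smaller than $s$, the candidate jumps to the position of $v_1$ and both scans start over.
The search is abandoned once $\delta$ reaches a given limit $D$.

\begin{algorithm}[ht]
$v_0\gets a$;\quad $v_1\gets\pi^r(a)$;\quad $s\gets v_1$;\quad $\delta\gets 0$;\quad $t\gets 0$\;
\While{$t<r$ and $\delta<D$}{
  $v_1\gets\pi(v_1)$;\quad $t\gets t+1$\;
  \If{$v_0<s$ or $v_1<s$\nllabel{line:test}}{
    $s\gets v_1$;\quad $\delta\gets\delta+t$;\quad $t\gets 0$\nllabel{line:jump}\;
  }
  $v_0\gets\pi(v_0)$\;
}
\Return{$(s,\delta)$}\;
\caption{$\Advance(a,r,D)$}
\label{alg:advance}
\end{algorithm}

Algorithm~\ref{alg:leader} decides whether $x$ is the leader of its cycle.
It keeps a rear pointer $a$, a front pointer $b$, and the number $d$ of steps by which $b$ is ahead of $a$.
The iteration of its loop with $r=2^j$ is called \emph{round~$j$}.
The rear pointer moves first, with the limit $d$, so a failing test does not pay for a long search that the next surviving test on the cycle makes anyway.
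The limit $n$ used for the front pointer is never reached.
See Figure~\ref{fig:run} for an example.

\begin{algorithm}[ht]
$a\gets x$;\quad $b\gets\pi(x)$;\quad $d\gets 1$;\quad $r\gets 1$\;
\While{$a\neq b$}{
  $(a,\delta_0)\gets\Advance(a,r,d)$\nllabel{line:rear}\;
  \If{$\delta_0\geq d$}{\Return{$\FALSE$}\;}
  $(b,\delta_1)\gets\Advance(b,r,n)$\nllabel{line:front}\;
  $d\gets d+\delta_1-\delta_0$;\quad $r\gets 2r$\;
}
\Return{$\TRUE$}\;
\caption{$\Leader(x)$}
\label{alg:leader}
\end{algorithm}

\begin{figure}[ht]
\centering
\begin{tabular}{r|ccccccccccccc}
position $i$ & 0&1&2&3&4&5&6&7&8&9&10&11&12\\
element $c[i]$ & 1&7&4&9&2&10&6&11&3&12&5&8&1\\
\hline
after round 0 & 2&2&4&4&6&6&8&8&10&10&12&12&14\\
after round 1 & 4&4&8&8&8&8&12&12&12&12&16&16&16\\
after round 2 & 12&12&12&12&12&12&24&24&24&24&24&24&24
\end{tabular}
\caption{A cycle of length $12$ whose $1$-, $2$-, and $4$-minima are the multiples of $2$, $4$, and $12$, respectively.
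Column $i$ shows the positions of a pointer that starts at $i$.
The test of $c[i]$ follows columns $i$ and $i+1$ and fails when they agree.
Only the test of $c[5]=10$ succeeds.}
\label{fig:run}
\end{figure}

\begin{theorem}
\label{thm:constant}
Algorithm~\ref{alg:leader} returns $\TRUE$ for exactly one element of each cycle of $\pi$.
Its calls on all elements of a cycle of length $N$ make at most $N+16N\lceil\log N\rceil$ queries in total.
Calling it for $x=1,\ldots,n$ solves the cycle leader problem in $O(n\log n)$ time and constant workspace.
\end{theorem}

With more workspace, the tests can be stopped early.
Few elements are then still undecided, and Algorithm~\ref{alg:tradeoff} stores them and picks one from each remaining cycle.

\begin{algorithm}[ht]
$K\gets$ the least power of $2$ that is at least $n/S$;\quad $J\gets 2\log K+1$;\quad $Z\gets\emptyset$\;
\For{$x\gets 1$ \KwTo $n$}{
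  run $\Leader(x)$, interrupting it if it is about to begin round $J$\;
  \lIf{it returned $\TRUE$}{report $x$}
  \lIf{it was interrupted}{add $x$ to $Z$}
}
\For{$x\gets 1$ \KwTo $n$}{
  \lIf{$x\in Z$}{report $x$, and walk around its cycle removing all elements from $Z$}
}
\caption{Cycle leaders with $O(S)$ bits of workspace}
\label{alg:tradeoff}
\end{algorithm}

\begin{theorem}
\label{thm:tradeoff}
For $\log n\leq S\leq n/2$, the cycle leader problem can be solved deterministically in $O(n\log(n/S))$ time with $O(S)$ bits of workspace.
\end{theorem}

For the lower bound, we let an algorithm query both $\pi$ and $\pi^{-1}$ and use random bits.
It \emph{uses $S$ bits} if its entire internal state always fits in $S$ bits.

\begin{theorem}
\label{thm:lower}
Let $S$ be an integer with $\log n\leq S\leq n/2^{15}$, and let $k=\lfloor\frac15\log(n/S)\rfloor$.
There is a probability distribution on the permutations of $[n]$ on which every algorithm that uses $S$ bits has probability at most $4/n$ of solving the cycle leader problem within $nk/80$ queries.
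\end{theorem}

For larger $S$, time $\Omega(n)$ is needed just to write the output for the identity permutation.
The last two theorems therefore give the following.

\begin{corollary}
For $\log n\leq S\leq n/2$, the time needed to solve the cycle leader problem with $O(S)$ bits of workspace is $\Theta(n\log(n/S))$.
This holds for deterministic, Las Vegas, and bounded-error algorithms, with or without access to $\pi^{-1}$.
\end{corollary}

\section{Correctness and optimality of the algorithms}
\label{sec:correctness}

We first prove Theorems~\ref{thm:constant} and~\ref{thm:tradeoff}, and then we derive Theorem~\ref{thm:lower} from a lemma whose proof is postponed to the next section.
Fix a cycle of length $N$, with the notation of Section~\ref{sec:terminology}.

\begin{lemma}
\label{lem:invariant}
In a call $\Advance(c[i],r,D)$, the following holds whenever the loop condition is evaluated, where $m=i+r+\delta$:
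\begin{enumerate}
\item\label{inv:pointers} $0\leq t\leq r$, $s=c[m]$, $v_0=c[m-r+t]$, and $v_1=c[m+t]$;
\item\label{inv:scanned} $c[m]\leq c[j]$ for all $j$ with $m-r\leq j<m-r+t$ or $m\leq j\leq m+t$;
\item\label{inv:target} $m\leq f_r(i)$.
\end{enumerate}
\end{lemma}

\begin{proof}
The statements hold initially, when $m=i+r$ and $t=0$.
Consider an iteration, and let $m$ and $t<r$ denote the values at its beginning.
Line~\ref{line:test} compares $c[m]$ with $c[m-r+t]$ and $c[m+t+1]$.
If neither is smaller, then the statements hold afterwards with $t+1$ in place of $t$.

Suppose that $c[j]<c[m]$ for some $j\in\{m-r+t,\,m+t+1\}$.
Every position $h$ with $m\leq h\leq m+t$ satisfies $|h-j|\leq r$, and it satisfies $c[h]\geq c[m]>c[j]$ by statement~\ref{inv:scanned}.
Hence none of these positions is an $r$-minimum, and statement~\ref{inv:target} yields $m+t+1\leq f_r(i)$.
The new candidate is $m'=m+t+1$, and the iteration ends with $s=v_1=c[m']$, $v_0=c[m'-r]$, and the counter reset to $0$.
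All three statements hold again.
\end{proof}

\begin{lemma}
\label{lem:advance}
Let $r,D\geq 1$ and $\delta^*=f_r(i)-i-r$.
If $\delta^*<D$, then $\Advance(c[i],r,D)$ returns $(c[f_r(i)],\delta^*)$.
Otherwise, it returns a pair $(s,\delta)$ with $\delta\geq D$.
The call makes at most $3r+2\min(\delta^*,D)$ queries.
\end{lemma}

\begin{proof}
Each iteration increases $\delta+t$ by exactly $1$, and Lemma~\ref{lem:invariant} gives $\delta\leq\delta^*$ and $t\leq r$, so the loop ends.
If it ends with $\delta<D$, then $t=r$, and $m$ is an $r$-minimum by statement~\ref{inv:scanned}.
As $i+r\leq m\leq f_r(i)$, we have $m=f_r(i)$ and $\delta^*=\delta<D$, and there have been $\delta^*+r$ iterations.
If it ends with $\delta\geq D$, then $\delta^*\geq D$.
In this case, the last iteration has executed line~\ref{line:jump} and increased $\delta$ by at most $r$, so there have been fewer than $D+r$ iterations.
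The call makes $r$ queries before the loop and two in each iteration.
\end{proof}

We describe the routes of the pointers and the gaps between them by setting, for $i\in\setZ$ and $j\geq 0$,
\[
g_0(i)=i,\qquad g_{j+1}(i)=f_{2^j}(g_j(i)),\qquad d_j(i)=g_j(i+1)-g_j(i).
\]
We say that $i$ is \emph{active at level $j$} if $0<d_j(i)<N$.

\begin{lemma}
\label{lem:gaps}
For every $j\geq 0$, the following holds:
\begin{enumerate}
\item\label{gap:sum} the numbers $d_j(0),\ldots,d_j(N-1)$ are non-negative and sum to $N$;
\item\label{gap:stable} if $i$ is not active at level $j$, then $d_{j+1}(i)=d_j(i)$;
\item\label{gap:large} if $i$ is active at level $j$, then $d_j(i)>2^{j-1}$ and $2^j<N$.
\end{enumerate}
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:basic}, $g_j$ is non-decreasing and $g_j(i+N)=g_j(i)+N$.
This gives statement~\ref{gap:sum} and shows that $d_j$ has period $N$.
Statement~\ref{gap:stable} holds because $f_{2^j}$ preserves the differences $0$ and $N$.

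Let $i$ be active at level $j$.
If $j=0$, then $d_j(i)=1>2^{j-1}$.
If $j\geq 1$, then $g_j(i)$ and $g_j(i+1)$ are distinct $2^{j-1}$-minima at distance less than $N$, so $d_j(i)>2^{j-1}$ by Lemma~\ref{lem:basic}.
By statement~\ref{gap:sum}, at least two of $0,\ldots,N-1$ are active at level $j$, whence $2^j<N$.
\end{proof}

\begin{lemma}
\label{lem:rounds}
Let $j^*$ be the least level at which $i$ is not active.
The call $\Leader(c[i])$ performs exactly the rounds $0,\ldots,j^*-1$.
It returns $\TRUE$ if $d_{j^*}(i)=N$ and $\FALSE$ if $d_{j^*}(i)=0$.
In round $j$, it makes at most $14d_j(i)+2d_{j+1}(i)$ queries.
\end{lemma}

\begin{proof}
We show by induction on $j$ that if the loop condition is evaluated after $j$ rounds, then
\[
a=c[g_j(i)],\qquad b=c[g_j(i+1)],\qquad d=d_j(i)>0,\qquad r=2^j.
\]
This is true for $j=0$, so suppose that it is true for some $j$.
Since $0<d\leq N$, we have $a=b$ if and only if $d=N$.
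The call therefore returns $\TRUE$ at this point if $d_j(i)=N$, and otherwise $i$ is active at level $j$ and round $j$ begins.

Let $\alpha=g_j(i)$ and $\beta=\alpha+d$.
By Lemma~\ref{lem:advance}, line~\ref{line:rear} yields $\delta_0\geq d$ if and only if $f_r(\alpha)\geq\beta+r$.
By the definition of $f_r$, this is equivalent to $f_r(\alpha)=f_r(\beta)$.
Thus round $j$ returns $\FALSE$ exactly when $d_{j+1}(i)=0$.
Otherwise, line~\ref{line:rear} yields $a=c[f_r(\alpha)]$ and $\delta_0=f_r(\alpha)-\alpha-r$.
Since $f_r(\beta)-\beta-r<N\leq n$, line~\ref{line:front} yields $b=c[f_r(\beta)]$ and $\delta_1=f_r(\beta)-\beta-r$.
Hence $d+\delta_1-\delta_0=d_{j+1}(i)$, which completes the induction.

Line~\ref{line:rear} makes at most $3r+2d_j(i)$ queries.
If line~\ref{line:front} is reached, then $\delta_0<d$ implies $\delta_1<d_{j+1}(i)$, so that line makes at most $3r+2d_{j+1}(i)$ queries.
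Finally, $r<2d_j(i)$ by Lemma~\ref{lem:gaps}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:constant}]
Let $J=\lceil\log N\rceil$.
By Lemma~\ref{lem:gaps}, no position is active at level $J$, so exactly one $i\in\{0,\ldots,N-1\}$ has $d_J(i)=N$ and all others have $d_J(i)=0$.
By Lemma~\ref{lem:gaps}\,(\ref{gap:stable}) and Lemma~\ref{lem:rounds}, the test returns $\TRUE$ for this $c[i]$ and for no other element of the cycle.

Each call makes one query before its first round and performs at most $J$ rounds.
By Lemma~\ref{lem:rounds} and Lemma~\ref{lem:gaps}\,(\ref{gap:sum}), the number of queries made in round $j$ by all $N$ calls together is at most
\begin{equation}
\label{eq:round}
\sum_{i=0}^{N-1}\bigl(14d_j(i)+2d_{j+1}(i)\bigr)=16N.
\end{equation}
The running time is proportional to the number of queries.
There is no recursion, and every variable holds an integer between $0$ and $2n$.
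\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:tradeoff}]
If $S<n^{2/3}$, then $\log n<3\log(n/S)$ and Theorem~\ref{thm:constant} suffices.
Assume that $S\geq n^{2/3}$, and use Algorithm~\ref{alg:tradeoff}.

By Lemmas~\ref{lem:gaps} and~\ref{lem:rounds}, the first loop reports $c[i]$ if $d_J(i)=N$ and adds $c[i]$ to $Z$ if $i$ is active at level $J$.
By Lemma~\ref{lem:gaps}\,(\ref{gap:sum}), each cycle therefore either has one element reported and none in $Z$, or has none reported and at least one in $Z$.
The second loop reports one element from each cycle of the latter kind, so the output is correct.
By~\eqref{eq:round}, the tests take $O(nJ)=O(n\log(n/S))$ time.
The rest of the algorithm consists of $O(n)$ steps and operations on $Z$.

It remains to represent $Z$.
Every position active at level $J$ has $d_J(i)>2^{J-1}=K^2$, so $|Z|\leq n/K^2$.
Split $[n]$ into groups of $K$ consecutive integers, and keep one flag per group telling whether the first loop adds any of its elements to $Z$.
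Keep also the $K$-bit characteristic vectors of the flagged groups, concatenated in order.
These take at most $K|Z|\leq n/K\leq S$ bits.
Both arrays can be written during the first loop, which produces the elements of $Z$ in increasing order.

To locate the vector of a group, we need the number of flags set before it.
This is the standard rank operation~\cite{Jac89}: store the answer for every $\lceil\frac12\log n\rceil$-th group, together with a table of the numbers of ones in all bit strings of that length.
This takes $O(n)$ time and $O(n/K+\sqrt n\log n)=O(S)$ bits.
A membership test or a removal then takes constant time, and it leaves the flags unchanged.
\end{proof}

We turn to Theorem~\ref{thm:lower}.
With $S$ and $k\geq 3$ as in its statement, let
\[
L=2^k,\qquad u=3S,\qquad q=kuL.
\]
Since $SL^5\leq n$, $3k^2\leq L^2$, and $L\geq 8$, we have
\begin{equation}
\label{eq:parameters}
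kqL^2\leq n\qquad\text{and}\qquad q\leq\frac{3nk}{L^4}\leq\frac{3nk}{4096}.
\end{equation}
Let $M$ be the largest multiple of $L$ that is at most $n/(2k)$.
Then $M\geq n/(4k)$, because~\eqref{eq:parameters} implies $L\leq n/(4k)$.
Let $\Pi$ be the set of permutations of $[n]$ that consist of
\begin{itemize}
\item $M/\ell$ cycles of length $\ell$ for each $\ell\in\{2,4,\ldots,2^k\}$, called \emph{short} cycles, and
\item one cycle of length $n-kM\geq n/2$, called the \emph{long} cycle.
\end{itemize}
The short cycles have total length $kM\geq n/4$.
From now on, $\pi$ is drawn uniformly at random from $\Pi$.

We consider decision trees whose inner nodes query $\pi$ or $\pi^{-1}$ and whose leaves are labeled by subsets of $[n]$.
Such a tree is \emph{lucky} on $\pi$ if the elements in the label of the leaf reached by $\pi$ lie on distinct cycles of $\pi$, and the short cycles among these have total length greater than $18q/k$.

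\begin{lemma}
\label{lem:main}
Every decision tree of depth at most $q$ is lucky with probability at most $4\cdot 2^{-u}$.
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:lower}]
We may assume that the algorithm takes its random bits from a new independent string after each query, and we fix all these strings.
What the algorithm does after a query is then determined by its state, the number of queries made so far, and the answers to its later queries.

Cut the computation into \emph{blocks} by starting a new block after every $q$-th query.
A computation with at most $nk/80$ queries has at most $B=\lfloor nk/(80q)\rfloor+1$ blocks.
By~\eqref{eq:parameters},
\[
Bq\leq\frac{nk}{80}+\frac{3nk}{4096}<\frac{nk}{72},
\]
and in particular $B\leq n$.
For each block number and each of the at most $2^S$ states at its beginning, the block is a decision tree of depth at most $q$, whose leaves we label by the elements reported in the block.
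These trees do not depend on $\pi$.

Suppose that the algorithm solves the problem on $\pi$ within $nk/80$ queries.
The elements reported in any one block lie on distinct cycles, and every short cycle has an element reported in some block.
Hence some block accounts for short cycles of total length at least $n/(4B)>18q/k$, and its tree is lucky on $\pi$.
By Lemma~\ref{lem:main} and the union bound, this has probability at most
$n\cdot 2^S\cdot 4\cdot 2^{-3S}\leq 4/n$.
The same bound holds after averaging over the random strings.
\end{proof}

\section{Proof of Lemma~\ref{lem:main}}
\label{sec:main-lemma}

Fix a decision tree of depth at most $q$.
Every query \emph{reveals} one arc of $\pi$, and we may assume that the tree never asks for an arc that is already revealed.
We bound separately the cycles that the tree reveals completely and those that it reports without doing so.

\subsection{Auxiliary concepts}

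For a set $\tau$ of arcs, let $\Pi_\tau$ be the set of permutations in $\Pi$ that contain all arcs of $\tau$.
If $\Pi_\tau$ is non-empty, then $\tau$ forms disjoint directed paths and cycles.
We call these cycles \emph{closed}, and we call an element \emph{open} if it lies on no closed cycle.
Conditioned on reaching a node of the tree with the set $\tau$ of revealed arcs, $\pi$ is uniform in $\Pi_\tau$.

\begin{lemma}
\label{lem:switching}
Let $|\tau|\leq n/8$, let $\pi$ be uniform in $\Pi_\tau\neq\emptyset$, and let $x$ be an open element.
For each $\ell\in\{2,4,\ldots,2^k\}$, the probability that $x$ lies on a cycle of length $\ell$ is at most $2/k$.
The probability that $x$ lies on a short cycle is at most $2/3$.
\end{lemma}

\begin{proof}
Let $A_\ell$ and $A_\infty$ be the sets of permutations in $\Pi_\tau$ in which $x$ lies on a cycle of length $\ell$ and on the long cycle, respectively.
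Follow the arcs of $\tau$ backward from $x$ for as long as possible, and let $x_1$ be the element reached.
It exists because $x$ is open, it depends only on $\tau$ and $x$, and no arc of $\tau$ enters it.

Let $\pi\in A_\ell$, and let $x_1,\ldots,x_\ell$ be the cycle of $x$.
Choose consecutive elements $y_0,y_1,\ldots,y_{\ell+1}$ of the long cycle such that neither $(y_0,y_1)$ nor $(y_\ell,y_{\ell+1})$ belongs to $\tau$.
There are at least $n/2-2|\tau|\geq n/4$ choices.
Obtain $\pi'$ from $\pi$ by replacing the arcs
\[
(x_\ell,x_1),\ (y_0,y_1),\ (y_\ell,y_{\ell+1})
\qquad\text{with}\qquad
(y_0,x_1),\ (x_\ell,y_{\ell+1}),\ (y_\ell,y_1).
\]
This puts $x_1,\ldots,x_\ell$ in place of $y_1,\ldots,y_\ell$ on the long cycle and closes $y_1,\ldots,y_\ell$ into a cycle.
The cycle lengths are preserved and no arc of $\tau$ is removed, so $\pi'\in A_\infty$.

The pair $(\pi',y_1)$ determines $\pi$ and the choice made, since all the elements involved can be read from $\pi'$ starting at $x_1$ and $y_1$.
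For a given $\pi'$, there are at most $M\leq n/(2k)$ possibilities for $y_1$, because $y_1$ lies on a cycle of $\pi'$ of length $\ell$.
Hence $|A_\ell|\cdot n/4\leq|A_\infty|\cdot n/(2k)$, that is, $|A_\ell|\leq(2/k)|A_\infty|$.
This gives the first claim.
Summing over the $k$ values of $\ell$ gives $\sum_\ell|A_\ell|\leq 2|A_\infty|$, and the second claim follows.
\end{proof}

We also need a standard tail bound, in the following form.

\begin{lemma}
\label{lem:tail}
Let $\FFF_0\subseteq\cdots\subseteq\FFF_q$ be a filtration.
For $1\leq i\leq q$, let $w_i\in[0,L]$ be $\FFF_{i-1}$-measurable, and let $\xi_i\in\{0,1\}$ be $\FFF_i$-measurable with $\Pr[\xi_i=1\mid\FFF_{i-1}]\leq p$.
If $\sum_iw_i\leq W$ always holds, then $\Pr\bigl[\sum_iw_i\xi_i\geq 2pW+uL\bigr]\leq 2^{-u}$.
\end{lemma}

\begin{proof}
For $0\leq y\leq 1$, we have $2^y\leq 1+y$, and for $y\geq 0$, we have $1+y\leq 4^y$.
Hence $\Exp[2^{w_i\xi_i/L}\mid\FFF_{i-1}]\leq 1+pw_i/L\leq 2^{2pw_i/L}$.
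It follows that $2^{\sum_i(w_i\xi_i-2pw_i)/L}$ has expectation at most $1$, and the claim follows from Markov's inequality.
\end{proof}

An element is \emph{seen} once it is an endpoint of a revealed arc.
A query is \emph{fresh} if its argument has not been seen before, and that argument is then called a \emph{seed}.
By a \emph{revealed path}, we mean a component of the revealed arcs that is not a cycle.
By induction, every revealed path and every closed cycle contains a seed.
A query that is not fresh has its argument at an end of a revealed path, and it either closes this path or makes it longer.

Such a query is an \emph{attempt} of \emph{weight} $\ell$ if the path contains exactly one seed and has exactly $\ell$ elements, where $\ell\in\{2,4,\ldots,2^k\}$.
The attempt \emph{succeeds} if it closes the path.

\begin{observation}
\label{obs:attempts}
On every branch of the tree, the weights of the attempts sum to at most $2q$.
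\end{observation}

\begin{proof}
Say that a seed $z$ \emph{owns} the fresh query with argument $z$ and every query made at an end of a revealed path whose only seed is $z$.
Each query has at most one owner.
The attempts owned by $z$ have strictly increasing weights, which are powers of $2$.
If the last one has weight $\ell$, then their weights sum to less than $2\ell$.

Consider the path $P$ on which this last attempt is made, and a query that revealed an arc of $P$.
Its argument was either a new seed, which must be $z$, or an end of a revealed subpath of $P$, whose only seed must be $z$.
So $z$ owns the $\ell-1$ queries that revealed $P$, as well as the attempt itself.
The weights of the attempts owned by $z$ thus sum to at most twice the number of queries owned by $z$.
\end{proof}

\subsection{Closed cycles}

Consider the cycles that are closed when the tree reaches a leaf.
All of them are short, because $q<n/2$.
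In both applications of Lemma~\ref{lem:tail} below, branches with fewer than $q$ queries are padded with steps that have $w_i=\xi_i=0$.

\begin{lemma}
\label{lem:one-seed}
With probability at least $1-2^{-u}$, the closed cycles with exactly one seed have total length at most $8q/k+uL$.
\end{lemma}

\begin{proof}
The query that reveals the last arc of such a cycle is a successful attempt, and its weight is the length of the cycle.
Let $\FFF_i$ be generated by the answers to the first $i$ queries.
Let $w_i$ be the weight of the $i$-th query if it is an attempt and $0$ otherwise, and let $\xi_i$ indicate that it is a successful attempt.
An attempt of weight $\ell$ succeeds only if its argument, which is open, lies on a cycle of length $\ell$.
As $q\leq n/8$ by~\eqref{eq:parameters}, Lemma~\ref{lem:switching} bounds the conditional probability of this by $p=2/k$.
By Observation~\ref{obs:attempts}, we can apply Lemma~\ref{lem:tail} with $W=2q$.
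\end{proof}

\begin{lemma}
\label{lem:many-seeds}
With probability at least $1-2^{-u}$, the closed cycles with two or more seeds have total length at most $4q/k+uL$.
\end{lemma}

\begin{proof}
Call a fresh query a \emph{collision} if its argument lies on a short cycle that contains an earlier seed.
The total length in question is at most $L$ times the number of collisions.

Fix $\sigma\in\Pi$ and generate $\pi$ as $\phi^{-1}\circ\sigma\circ\phi$, where $\phi$ is a uniformly random permutation of $[n]$.
Let $\FFF_i$ be generated by the answers to the first $i$ queries and the values of $\phi$ on the elements seen in these queries.
These values determine the answers, because $(x,y)$ is an arc of $\pi$ if and only if $(\phi(x),\phi(y))$ is an arc of $\sigma$.
Conditioning on $\FFF_i$ therefore amounts to fixing $\phi$ on a set of at most $2q$ elements, and $\phi$ remains uniform subject to that.

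If the next query is fresh and has argument $x$, then $\phi(x)$ is uniform among at least $n-2q\geq n/2$ values.
The query is a collision if and only if $\phi(x)$ lies on a short cycle of $\sigma$ that contains the image of an earlier seed, and there are at most $qL$ such values.
We apply Lemma~\ref{lem:tail} with $\xi_i$ indicating a collision, $w_i=L$, $W=qL$, and $p=2qL/n$.
By~\eqref{eq:parameters}, we have $2pW=4q^2L^2/n\leq 4q/k$.
\end{proof}

\subsection{Open elements and the end of the proof}

\begin{lemma}
\label{lem:open}
The probability that the label of the leaf reached contains at least $4u$ open elements, and that they all lie on distinct cycles of $\pi$, is at most $2\cdot 2^{-u}$.
\end{lemma}

\begin{proof}
Condition on reaching a particular leaf whose label contains at least $4u$ open elements, and let $\tau$ be the set of arcs revealed at that leaf.
Fix two disjoint sets of $2u$ of these elements.
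If the open elements of the label lie on distinct cycles, then at most one lies on the long cycle, so the elements of one of the two sets lie on distinct short cycles.

Let $\{y_1,\ldots,y_{2u}\}$ be either set.
Condition further on the cycles of $y_1,\ldots,y_{i-1}$, assuming that they are short, and let $\tau'$ consist of their arcs together with $\tau$.
Then $\pi$ is uniform in $\Pi_{\tau'}$, and $|\tau'|\leq q+2uL\leq 2q\leq n/8$ by~\eqref{eq:parameters}.
Either $y_i$ lies on one of these cycles, or it is open with respect to $\tau'$.
In the latter case, it lies on a short cycle with probability at most $2/3$, by Lemma~\ref{lem:switching}.
Hence $y_1,\ldots,y_{2u}$ lie on distinct short cycles with probability at most $(2/3)^{2u}\leq 2^{-u}$.
The union bound over the two sets completes the proof.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:main}]
With probability at least $1-4\cdot 2^{-u}$, the bounds of Lemmas~\ref{lem:one-seed} and~\ref{lem:many-seeds} hold and the event of Lemma~\ref{lem:open} does not occur.
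Suppose that this is the case and that the elements of the label lie on distinct cycles.
Then fewer than $4u$ of them are open, and the others lie on closed cycles.
Since $uL=q/k$, the short cycles that meet the label have total length at most
\[
\Bigl(\frac{8q}{k}+uL\Bigr)+\Bigl(\frac{4q}{k}+uL\Bigr)+4uL=\frac{18q}{k}.
\]
Thus the tree is not lucky on $\pi$.
\end{proof}

\section{Concluding remarks}
\label{sec:conclusion}

After a leader is reported, one more walk around its cycle finds the length and the smallest element of the cycle.
The same walk can move the item at each index $x$ of an array to the index $\pi(x)$, holding only a constant number of items outside the array.
These walks take $O(n)$ time in total and do not affect the tests.
An array can therefore be permuted according to a read-only permutation in $O(n\log n)$ time and constant workspace, deterministically, with $O(n)$ moves.
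With $O(S)$ bits, the time becomes $O(n\log(n/S))$.
The same bounds hold for computing the number of cycles and the sign of $\pi$.

Theorem~\ref{thm:lower} applies to every permuting algorithm that rotates the cycles one at a time, since such an algorithm can report a leader whenever it starts a rotation.
It does not cover algorithms that rearrange the array by arbitrary swaps, and we do not know whether these can be faster.
Its proof also depends on the output being long.
We leave open whether $\Omega(n\log n)$ queries are needed in constant workspace just to count the cycles of a permutation, or to decide whether it is even.

\begin{thebibliography}{99}

\bibitem{AW18}
M.~Abrahamsen and B.~Walczak.
Common tangents of two disjoint polygons in linear time and constant workspace.
\emph{ACM Trans.\ Algorithms} 15(1):12:1--12:21, 2018.

\bibitem{BC82}
A.~Borodin and S.~Cook.
A time-space tradeoff for sorting on a general sequential model of computation.
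\emph{SIAM J.\ Comput.} 11(2):287--297, 1982.

\bibitem{DKR82}
D.~Dolev, M.~Klawe, and M.~Rodeh.
An $O(n\log n)$ unidirectional distributed algorithm for extrema finding in a circle.
\emph{J.\ Algorithms} 3(3):245--260, 1982.

\bibitem{DGP21}
B.~Dudek, P.~Gawrychowski, and K.~Pokorski.
Strictly in-place algorithms for permuting and inverting permutations.
In \emph{Proc.\ WADS}, 2021. arXiv:2101.03978.

\bibitem{EMR16}
H.~El-Zein, J.~I. Munro, and M.~Robertson.
Raising permutations to powers in place.
In \emph{Proc.\ ISAAC}, 2016.

\bibitem{ES81}
S.~Even and Y.~Shiloach.
An on-line edge-deletion problem.
\emph{J.\ ACM} 28(1):1--4, 1981.

\bibitem{FMP95}
F.~E. Fich, J.~I. Munro, and P.~V. Poblete.
Permuting in place.
\emph{SIAM J.\ Comput.} 24(2):266--278, 1995. Preliminary version in \emph{Proc.\ FOCS}, 1990.

\bibitem{Gus19}
G.~Gu\'spiel.
An in-place, subquadratic algorithm for permutation inversion.
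arXiv:1901.01926, 2019.

\bibitem{HS80}
D.~S. Hirschberg and J.~B. Sinclair.
Decentralized extrema-finding in circular configurations of processors.
\emph{Commun.\ ACM} 23(11):627--628, 1980.

\bibitem{Jac89}
G.~Jacobson.
Space-efficient static trees and graphs.
In \emph{Proc.\ FOCS}, 1989.

\bibitem{Knu71}
D.~E. Knuth.
Mathematical analysis of algorithms.
In \emph{Proc.\ IFIP Congress}, 1971.

\bibitem{PKR84}
J.~Pachl, E.~Korach, and D.~Rotem.
Lower bounds for distributed maximum-finding algorithms.
\emph{J.\ ACM} 31(4):905--918, 1984.

\bibitem{Pet82}
G.~L. Peterson.
An $O(n\log n)$ unidirectional algorithm for the circular extrema problem.
\emph{ACM Trans.\ Program.\ Lang.\ Syst.} 4(4):758--762, 1982.

\end{thebibliography}

\end{document}
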